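\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{Linear rate of descent for a body of arbitrary weight\\ in a plane Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rigid body falls under gravity through a viscous incompressible fluid which fills the rest of the plane. For the linearized equations a constant force produces a speed which grows like $\log t$; this is the time-dependent form of the Stokes paradox. We prove that the Navier--Stokes equations remove this growth of the mean speed. For every shape, every weight and every initial state of finite energy, the depth of the body is eventually bounded above and below by positive multiples of $t$. For light bodies the mean velocity obeys Lamb's law. The upper bound follows from an estimate of the energy needed to carry a body along an arbitrary path.
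\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the speed reached, over long times, by a body which falls through an unbounded plane fluid. Let $S\subset\R^2$ be a bounded connected open set with smooth boundary and with centroid at the origin. At time $t$ the body occupies $S(t)=h(t)+R_{\vartheta(t)}S$, where $R_\vartheta$ is the rotation by the angle $\vartheta$. The fluid satisfies
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p=0,\qquad \nabla\cdot u=0
\qquad\text{in }\R^2\setminus\overline{S(t)},
\end{equation}
with the boundary conditions
\begin{equation}\label{BC}
u=h'+\vartheta'(x-h)^\perp\quad\text{on }\partial S(t),\qquad u\to0\quad\text{as }|x|\to\infty .
\end{equation}
The body has constant density $\varrho_S>0$, mass $M$ and moment of inertia $J$. It obeys Newton's laws
\begin{equation}\label{Newton}
Mh''=We-\int_{\partial S(t)}\Sigma n\,d\sigma,\qquad
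J\vartheta''=-\int_{\partial S(t)}(x-h)^\perp\cdot\Sigma n\,d\sigma .
\end{equation}
Here $\Sigma=\nabla u+\nabla u^{\top}-pI$, the normal $n$ points into the body, and the hydrostatic pressure has been subtracted. The resultant of weight and buoyancy is $We$, with $W>0$ and $|e|=1$. The viscosity and the density of the fluid have been scaled to one. We call \eqref{NS}--\eqref{Newton} the \emph{free-fall problem}, and we ask whether the mean speed $|h(t)|/t$ stays bounded.

The difficulty is specific to the plane. If a smooth localized force with resultant $We$ acts on a plane Stokes fluid initially at rest, the velocity at a fixed point is asymptotic to $(W/8\pi)(\log t)\,e$. For the free-fall problem the energy inequality gives the corresponding bound $|h(t)|=O(t\log t)$. Removing the logarithm requires the convective term to be used in an essential way.

\medskip

In three dimensions steady falls exist for all bodies, by the work of Weinberger \cite{Weinberger} and Serre \cite{Serre}. The latter paper also constructs time-dependent weak solutions. For global solvability of the plane fluid--body system we refer to Takahashi and Tucsnak \cite{TT} and to Cumsille and Takahashi \cite{CT}. The long-time behavior of a disk without gravity is studied by Ervedoza, Hillairet and Lacave \cite{EHL}.

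For \emph{steady} plane flows it is known that convection suppresses the logarithm. From the Oseen approximation Lamb \cite{Lamb} found that a cylinder moving at a small speed $U$ has drag $4\pi U/\log(1/U)$ to leading order. Finn and Smith \cite{FS} constructed the corresponding Navier--Stokes flows. Without any smallness, and following Gilbarg and Weinberger \cite{GW} and Amick \cite{Amick}, Korobkov, Pileckas and Russo \cite{KPR} proved that steady flows with finite Dirichlet integral converge at infinity.

The closest earlier result is the basic velocity estimate of Guillod, Korobkov and Ren \cite{GKR}, refined in \cite{KR,KZ}. It bounds the difference of the mean velocities of a steady flow on two concentric circles by the square root of the Dirichlet integral, uniformly in the outer radius. Its proof uses the maximum principle for the Bernoulli function $p+|u|^2/2$ and the level sets of that function. This maximum principle fails for time-dependent flows. For these, stability theorems are available near steady flows at small Reynolds number; see Maekawa \cite{Maekawa} and Watanabe \cite{Watanabe}. They do not apply to a heavy body, which may flutter, tumble and shed vortices. We know of no earlier bound better than $O(t\log t)$ for its depth.

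\medskip

Fix a point $x_0$ and radii $0<b\le a$ such that
\begin{equation}\label{ab}
B(x_0,b)\subset S\subset B(x_0,a).
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ with the following property. Let $W>0$ and
\[
\Lambda=1+\log\frac{\max\{a,1/W\}}{b}.
\]
Then every weak solution of the free-fall problem satisfies
\begin{align}
\limsup_{t\to\infty}\frac{|h(t)|}{t}&\le W\Big(\frac{\Lambda}{4\pi}+C\Lambda^{3/4}\Big),\label{upper}\\
\liminf_{t\to\infty}\frac{e\cdot h(t)}{t}&\ge c\,\min\Big\{W,\ \frac1{a\,(1+\log(a/b))}\Big\},\label{lower}
\end{align}
and its kinetic energy is $O(t)$. Moreover, there are $W_0,C_0>0$, depending only on $a$ and $b$, such that for $W<W_0$
\begin{equation}\label{lamb}
\limsup_{t\to\infty}\Big|\frac{h(t)}t-\frac W{4\pi}\Big(\log\frac1W\Big)e\Big|\le C_0\,W\Big(\log\frac1W\Big)^{7/8}.
\end{equation}
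\end{theorem}

Weak solutions are defined in Section~\ref{sec:weak}. No symmetry is assumed, and the bounds depend neither on the initial state nor on $\varrho_S$. Formula \eqref{lamb} is Lamb's law, and it shows that the constant $1/4\pi$ in \eqref{upper} is optimal. The theorem concerns the mean velocity. We do not claim that $h'(t)$ is bounded or converges, nor that the dependence on $W$ is optimal for heavy bodies.

\medskip

The proof has four steps. First, we replace the body by a localized source and smooth the flow. This is done in a Galilean invariant way, so that all errors are controlled by the dissipation alone. Second, we maximize one component of the velocity over each line orthogonal to it. The maximum is a subsolution of the viscous Burgers equation, with a source whose integral is bounded in terms of the dissipation. Third, we use two entropies of this equation to bound the displacement of any path which is not much faster than the subsolution. These steps give Theorem~\ref{cost}, which holds for arbitrary motions of a body. Finally, we combine that theorem with the balances of energy and momentum.

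Several of the tools are borrowed. Hillairet and Wittwer \cite{HW} replace a body in a steady flow by a compactly supported source by cutting off the stream function; we apply such a cut-off to the test fields and let it move. The error due to smoothing is the commutator used by Constantin, E and Titi \cite{CET}, and the entropies are those of Kruzhkov \cite{Kruzhkov}. The pressure is estimated by the theorem of Coifman, Lions, Meyer and Semmes \cite{CLMS}, as is customary in the steady plane theory.

\subsection{Notation and function spaces}

We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\langle x\rangle=1+|x|$. The vorticity of $u$ is $\omega=\partial_1u_2-\partial_2u_1$, and $(u)_{x,r}$ is the mean of $u$ over the disk $B(x,r)$. Function spaces are taken over $\R^2$ unless another set is indicated. The norm of $L^2$ is $\|\cdot\|$, and $\mathbb P$ is the Leray projector. Divergence-free fields $u\in H^1$ satisfy $\|\omega\|=\|\nabla u\|$. For a continuous function $g$ on $\R^2$ we set
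\[
[g]=\int_\R\ \sup_{x_2\in\R}|g(x_1,x_2)|\,dx_1 .
\]
The letters $c$ and $C$ denote positive absolute constants, except in Section~\ref{sec:light}.

We use the following result of \cite{CLMS}: if $u\in H^1(\R^2;\R^2)$, then $\det\nabla u$ belongs to the Hardy space $\mathcal H^1$, with norm at most $C\|\nabla u\|^2$. The Riesz transforms are bounded on $\mathcal H^1$, so that
\begin{equation}\label{clms}
\big\|\partial_1\partial_2\Delta^{-1}\det\nabla u\big\|_{L^1}\le C\|\nabla u\|^2 .
\end{equation}

\section{Weak solutions of the free-fall problem}\label{sec:weak}

In this section we fix the class of solutions and isolate the properties on which the displacement estimate depends.

\subsection{Definitions}

We extend $u$ to $S(t)$ by the rigid velocity of the body. We set $\varrho=\varrho_S$ in $S(t)$ and $\varrho=1$ elsewhere.

\begin{definition}\label{defweak}
A weak solution of the free-fall problem is a triple $(u,h,\vartheta)$, with $h$ and $\vartheta$ locally Lipschitz on $[0,\infty)$, such that:
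\begin{enumerate}
\item[(i)] $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ for all $T$, $\nabla\cdot u=0$, and $u=h'+\vartheta'(x-h)^\perp$ in $S(t)$;
\item[(ii)] for every divergence-free $w\in C_c^\infty(\R^2\times(0,\infty))$ whose symmetric gradient vanishes near $\{(x,t):x\in\overline{S(t)}\}$,
\begin{equation}\label{weak}
\iint\Big(\varrho u\cdot(\partial_tw+u\cdot\nabla w)-\nabla u:\nabla w\Big)dx\,dt
+\frac{W}{|S|}\int_0^\infty\!\!\int_{S(t)}e\cdot w\,dx\,dt=0;
\end{equation}
\item[(iii)] for some $E_0<\infty$ and almost every $t>0$,
\begin{equation}\label{energy}
\frac12\int\varrho|u(t)|^2dx+\int_0^t\|\nabla u\|^2d\tau\le E_0+We\cdot(h(t)-h(0)).
\end{equation}
\end{enumerate}
\end{definition}

This is the usual Leray--Hopf class, with $E_0$ the initial energy. In the next definition nothing is assumed about the forces which act near the moving point.

\begin{definition}\label{defmotion}
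Let $0<b\le a$ and $T>0$. A \emph{motion} on $(0,T)$ with radii $(a,b)$ is a pair $(u,X)$ such that:
\begin{enumerate}
\item[(i)] $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and $\nabla\cdot u=0$;
\item[(ii)] $X:[0,T]\to\R^2$ is Lipschitz, and $X'(t)=(u(t))_{X(t),b}$ for almost every $t$;
\item[(iii)] for every smooth divergence-free $w$ with compact support in the set $\{(x,t):0<t<T,\ |x-X(t)|>a\}$,
\begin{equation}\label{outside}
\iint\Big(u\cdot(\partial_tw+u\cdot\nabla w)-\nabla u:\nabla w\Big)dx\,dt=0 .
\end{equation}
\end{enumerate}
For a motion we set
\[
d(t)=\|\nabla u(t)\|,\qquad \D=\int_0^Td(t)^2\,dt,\qquad
N_0=\lim_{\tau\to0}\|u\|_{L^\infty(0,\tau;L^2)} .
\]
\end{definition}

Given a weak solution of the free-fall problem, let
\begin{equation}\label{defX}
X(t)=h(t)+R_{\vartheta(t)}x_0 .
\end{equation}
The mean of a rigid velocity over a disk is its value at the center. By \eqref{ab}, $(u,X)$ is therefore a motion with radii $(a,b)$ on every interval $(0,T)$. Also $|X-h|\le a$, because the centroid of $S$ lies in $B(x_0,a)$.

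Mollification in time shows that \eqref{weak} and \eqref{outside} remain valid for test fields which, together with their spatial derivatives, are only Lipschitz in $t$.

\subsection{Means over concentric disks}

The next lemma is where the constant $4\pi$ enters.

\begin{lemma}\label{means}
Let $u\in H^1$ be divergence-free, $x\in\R^2$ and $0<r\le R$. Then
\[
|(u)_{x,r}-(u)_{x,R}|\le\Big(\frac{1+\log(R/r)}{4\pi}\Big)^{1/2}\|\nabla u\| .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be the radial function which vanishes for $|y|\ge R$ and satisfies
\[
\nabla\Psi(y)=\frac y{2\pi}\Big(\frac1{\max\{|y|,r\}^2}-\frac1{\max\{|y|,R\}^2}\Big).
\]
Then $\Delta\Psi$ is the difference of the normalized indicator functions of $B(0,r)$ and $B(0,R)$. Since $\Delta u=\nabla^\perp\omega$, we get $(u)_{x,r}-(u)_{x,R}=(\nabla^\perp\Psi*\omega)(x)$. For every unit vector $\nu$,
\[
\|\nu\cdot\nabla^\perp\Psi\|^2\le\frac1{4\pi}\int_0^R\frac{s^3\,ds}{\max\{s,r\}^4}
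=\frac1{4\pi}\Big(\frac14+\log\frac Rr\Big).
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Displacement and dissipation}\label{sec:cost}

This section is devoted to the following estimate.

\begin{theorem}\label{cost}
Let $(u,X)$ be a motion on $(0,T)$ with radii $(a,b)$. Let $A\ge a$ and $\Lambda=1+\log(A/b)$. Then
\begin{equation}\label{eqcost}
|X(T)-X(0)|\le\Big(\sqrt{\frac\Lambda{4\pi}}+C\Lambda^{1/4}\Big)\sqrt{T\D}+CN_0\sqrt T+\frac{CT}A .
\end{equation}
\end{theorem}

To interpret \eqref{eqcost}, suppose that $N_0=0$ and that the mean speed $U=|X(T)-X(0)|/T$ is positive. The choice $A=\max\{a,2C/U\}$ gives
\[
\frac{\D}{T}\ \ge\ \frac{c\,U^2}{1+\log\big(\max\{a,1/U\}/b\big)} .
\]
Thus a given mean speed costs a mean power which does not tend to zero as $T\to\infty$, whatever the path and the means of propulsion.

\subsection{Reduction to two propositions}

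The first proposition removes the body.

\begin{proposition}\label{trunc}
Let $(u,X)$ be a motion with $a\le1$, and let $\Lambda=1+\log(1/b)$. There is a vector field $v$, which belongs to $W^{1,1}(0,T;H^j)$ for all $j$, such that:
\begin{enumerate}
\item[(i)] $\|v(0)\|_{H^1}\le CN_0$;
\item[(ii)] for almost every $t$ and all $x$ with $|x-X(t)|\le1$,
\[
|v(x,t)-X'(t)|\le\big(\sqrt{\Lambda/4\pi}+C\big)\,d(t);
\]
\item[(iii)] the field $f=\partial_tv+v\cdot\nabla v-\Delta v$ satisfies, for almost every $t$,
\[
[f_1(\cdot,t)]\le C\big(\sqrt\Lambda\,d(t)^2+d(t)\big).
\]
\end{enumerate}
\end{proposition}

The second one bounds the displacement of a path in such a field.

\begin{proposition}\label{path}
Let $v\in W^{1,1}(0,T;H^j)$ for all $j$. Let $f=\partial_tv+v\cdot\nabla v-\Delta v$, and assume that $G=\int_0^T[f_1]\,dt$ is finite. Set
\[
m(s,t)=\sup_{y\in\R}v_1(s,y,t).
\]
Let $\xi:[0,T]\to\R$ be Lipschitz and let $\varepsilon\in L^1(0,T)$ be nonnegative. Assume that, for almost every $t$,
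\begin{equation}\label{ride}
m(s,t)\ge\xi'(t)-\varepsilon(t)\qquad\text{for }\xi(t)\le s\le\xi(t)+1 .
\end{equation}
Then
\[
\xi(T)-\xi(0)\le\int_0^T\varepsilon\,dt+C\sqrt{T\big(G+\|v(0)\|_{H^1}^2\big)}+CT .
\]
\end{proposition}

These propositions are proved in Sections \ref{sec:trunc} and \ref{sec:burgers}. We first deduce the theorem from them.

\begin{proof}[Proof of Theorem \ref{cost}]
The pair $\big(Au(Ax,A^2t),\,X(A^2t)/A\big)$ is a motion on $(0,T/A^2)$ with radii $(a/A,b/A)$, and it has the same $\D$ and $N_0$. Under this scaling every term of \eqref{eqcost} is divided by $A$. We may thus assume that $A=1$. After a rotation, we may also assume that $X(T)-X(0)=(L,0)$ with $L\ge0$.

Let $v$ be given by Proposition~\ref{trunc}. Since $m(s,t)\ge v_1(s,X_2(t),t)$, condition \eqref{ride} holds with $\xi=X_1$ and $\varepsilon=(\sqrt{\Lambda/4\pi}+C)\,d$. Moreover,
\[
\int_0^T\varepsilon\,dt\le\big(\sqrt{\Lambda/4\pi}+C\big)\sqrt{T\D},\qquad
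G\le C\big(\sqrt\Lambda\,\D+T\big),
\]
where we used $d\le d^2+1$ and $\Lambda\ge1$. Proposition~\ref{path} now gives \eqref{eqcost}.
\end{proof}

\subsection{Removing the body: proof of Proposition \ref{trunc}}\label{sec:trunc}

We collect the vorticity near the body into a point vortex at $X(t)$, and then we smooth at unit scale.

\subsubsection{Construction of the field}

Fix a radial function $\gamma\in C_c^\infty(B(0,1))$ with $\gamma\ge0$ and $\int\gamma=1$, and write $\bar u=\gamma*u$. Let
\[
K=\gamma*\frac{x^\perp}{2\pi|x|^2},\qquad\text{so that}\qquad|\nabla^jK(x)|\le C_j\langle x\rangle^{-1-j}.
\]
Fix also $\chi\in C_c^\infty(B(0,3))$ with $\chi=1$ on $B(0,2)$. For a smooth function $\theta$ on $\R^2$ we define
\[
\theta^\sharp(y,t)=\chi(y-X(t))\,\big(\theta(y)-\theta(X(t))\big).
\]
The function $\theta-\theta^\sharp$ is constant in $y$ on $B(X(t),2)$, and
\begin{equation}\label{galilei}
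(\partial_t+X'\cdot\nabla)\,\theta^\sharp=(X'\cdot\nabla\theta)^\sharp .
\end{equation}
We apply this, componentwise, to $\theta_x(y)=K(x-y)$. The function $\theta_x^\sharp$ is supported in $B(X,3)$, and the mean value theorem gives
\begin{equation}\label{sharp}
|\nabla_x^j\nabla_y^l\theta_x^\sharp|\le C_{j,l}\,\langle x-X\rangle^{-2-j}\qquad(j,l\ge0).
\end{equation}
We set
\[
z(x,t)=\int\omega(y,t)\,\theta_x^\sharp(y,t)\,dy,\qquad v=\bar u-z .
\]
Using \eqref{sharp}, either directly or after an integration by parts in $y$, we find
\begin{equation}\label{zbound}
|\nabla^jz|\le C_j\min\{d,\|u\|\}\,\langle x-X\rangle^{-2-j}.
\end{equation}
In particular,
\begin{equation}\label{vbound}
\|v(t)\|_{H^j}\le C_j\|u(t)\|,\qquad\|\nabla v(t)\|_{L^\infty}\le C\,d(t).
\end{equation}

By Lemma~\ref{means}, $|X'-(u)_{X,1}|\le\sqrt{\Lambda/4\pi}\;d$. By Poincar\'e's inequality,
\[
\|u-(u)_{X,1}\|_{L^2(B(X,3))}\le Cd,
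\]
and hence $|\bar u(x)-(u)_{X,1}|\le Cd$ for $|x-X|\le1$. Together with \eqref{zbound}, this proves (ii).

We also have $\|\nabla\bar u\|_{L^4}\le Cd$, so Morrey's inequality gives $|\bar u(x)-\bar u(X)|\le Cd\,|x-X|^{1/2}$. Therefore
\begin{equation}\label{relative}
\|u-X'\|_{L^2(B(X,3))}\le C\sqrt\Lambda\,d,\qquad
|\bar u(x)-X'|\le C\sqrt\Lambda\,d\,\langle x-X\rangle^{1/2}.
\end{equation}

\subsubsection{The equation for the field}

Let $\theta\in C_c^\infty(\R^2)$ and $w_\theta=-\nabla^\perp\theta$. The field $w_\theta+\nabla^\perp\theta^\sharp$ is divergence-free and vanishes on $B(X(t),2)$. After multiplication by a cut-off function of time it is admissible in \eqref{outside}. We use the identities
\[
\int u\cdot\nabla^\perp\varphi=-\int\omega\varphi,\qquad u\cdot\nabla u=\tfrac12\nabla|u|^2+\omega u^\perp
\]
in the terms which contain $\theta^\sharp$. This gives, in the sense of distributions on $(0,T)$,
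\begin{multline}\label{tested}
\frac d{dt}\Big(\int u\cdot w_\theta-\int\omega\,\theta^\sharp\Big)
=\int\Big(u\cdot(u\cdot\nabla w_\theta)-\nabla u:\nabla w_\theta\Big)\\
-\int\omega\,(\partial_t+u\cdot\nabla+\Delta)\,\theta^\sharp .
\end{multline}

Identity \eqref{tested} extends to $\theta(y)=K_i(x-y)$. Indeed, replace $\theta$ by $\chi(y/R)\theta(y)$. For large $R$ this does not change $\theta^\sharp$, and the corresponding fields converge to $w_\theta$ in every $H^j$ as $R\to\infty$.

For this $\theta$ we have $w_\theta=\mathbb P(\gamma(x-\cdot)e_i)$, where $(e_1,e_2)$ is the standard basis. The left-hand side of \eqref{tested} is thus $\partial_tv_i(x,t)$. By \eqref{galilei}, and since $\nabla_y\theta_x=-\nabla_x\theta_x$, we obtain
\begin{equation}\label{veq}
\partial_tv=-\mathbb P\big(\gamma*(u\cdot\nabla u)\big)+\Delta\bar u+X'\cdot\nabla z-r,
\end{equation}
where
\[
r(x,t)=\int\omega\,\big((u-X')\cdot\nabla_y+\Delta_y\big)\theta_x^\sharp\,dy .
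\]
From \eqref{sharp} and \eqref{relative} we get
\begin{equation}\label{rbound}
|\nabla^jr|\le C_j\big(\sqrt\Lambda\,d^2+d\big)\langle x-X\rangle^{-2}.
\end{equation}
Also $\|\gamma*\nabla\cdot(u\otimes u)\|_{H^j}\le C_j\|u\|^2$. Hence the right-hand side of \eqref{veq} lies in $L^1(0,T;H^j)$ for every $j$. After a modification on a null set of times, $v\in W^{1,1}(0,T;H^j)$. Statement (i) now follows from \eqref{vbound} and continuity in time.

\subsubsection{Estimate of the source}

Fix $t$ such that $u(t)\in H^1$. Let $P=-\Delta^{-1}\partial_i\partial_j(u_iu_j)$, which belongs to $L^2$, and let $\bar P=\gamma*P$. Then
\[
\mathbb P\big(\gamma*(u\cdot\nabla u)\big)=\gamma*(u\cdot\nabla u)+\nabla\bar P,\qquad \Delta P=2\det\nabla u .
\]
Since $v\cdot\nabla v=\bar u\cdot\nabla\bar u-\bar u\cdot\nabla z-z\cdot\nabla v$, equation \eqref{veq} gives $f=-\nabla\bar P-f^{\rm c}+f^{\rm b}$, where
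\begin{align*}
f^{\rm c}&=\gamma*(u\cdot\nabla u)-\bar u\cdot\nabla\bar u,\\
f^{\rm b}&=-(\bar u-X')\cdot\nabla z-z\cdot\nabla v+\Delta z-r .
\end{align*}
We treat the three terms in turn.

The function $\partial_1\bar P$ is smooth and tends to zero at infinity. Integrating in $x_2$ and using \eqref{clms}, we get
\[
[\partial_1\bar P]\le\|\partial_2\partial_1\bar P\|_{L^1}\le Cd^2 .
\]

For the commutator, Poincar\'e's inequality gives
\[
|f^{\rm c}(x)|=\Big|\int\gamma(x-y)\big(u(y)-\bar u(x)\big)\cdot\nabla u(y)\,dy\Big|
\le C\int_{B(x,1)}|\nabla u|^2 .
\]
The last integral is at most the integral over the strip $\{|y_1-x_1|<1\}$. Hence $[f_1^{\rm c}]\le Cd^2$.

Finally, \eqref{zbound}, \eqref{vbound}, \eqref{relative} and \eqref{rbound} give
\[
|f^{\rm b}|\le C\big(\sqrt\Lambda\,d^2+d\big)\langle x-X\rangle^{-2},
\]
and $[\langle\cdot-X\rangle^{-2}]=2$. This proves (iii), and Proposition~\ref{trunc} is established. \qed

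\subsection{The Burgers inequality: proof of Proposition \ref{path}}\label{sec:burgers}

We write $x=(s,y)$. The field $v$ is continuous on $[0,T]$ with values in every $H^j$. Consequently its spatial derivatives are bounded, and $v\to0$ as $|x|\to\infty$, uniformly in $t$. It follows that:
\begin{itemize}
\item $m$ is continuous and nonnegative, and tends to zero as $|s|\to\infty$, uniformly in $t$;
\item the supremum defining $m$ is attained wherever $m>0$;
\item $m(\cdot,t)$ is Lipschitz and semiconvex, uniformly in $t$;
\item $m(s,\cdot)$ is absolutely continuous, with $|\partial_tm|\le\|\partial_tv(t)\|_{L^\infty}\in L^1(0,T)$.
\end{itemize}
Let $g(s,t)=\sup_y|f_1(s,y,t)|$, so that $\iint g=G$. For $k>0$ we introduce the entropy and its flux
\[
n_k=(m-k)_+,\qquad q_k=\tfrac12(m^2-k^2)_+ .
\]
Both are continuous and have compact support in $\R\times[0,T]$.

\subsubsection{Entropy inequalities}

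\begin{lemma}\label{entropy}
For every $k>0$ there is a nonnegative measure $\mu_k$ on $\R\times(0,T)$ such that
\begin{equation}\label{kruzhkov}
\partial_tn_k+\partial_sq_k-\partial_s^2n_k=g-\mu_k .
\end{equation}
Its total mass is at most $G+\int n_k(s,0)\,ds$.
\end{lemma}

\begin{proof}
By semiconvexity, $\partial_s^2m(\cdot,t)$ is a measure whose singular part is nonnegative. Denote by $m_{ss}$ the density of its absolutely continuous part. At almost every $(s,t)$ the following three properties hold. The function $m(\cdot,t)$ has a second-order Taylor expansion at $s$, with second derivative $m_{ss}$. The function $m(s,\cdot)$ is differentiable at $t$. The map $v:[0,T]\to H^2$ is differentiable at $t$.

Consider such a point with $m(s,t)>0$, and choose $y_*$ with $m(s,t)=v_1(s,y_*,t)$. The function $m-v_1(\cdot,y_*,\cdot)$ is nonnegative and vanishes at $(s,t)$. Hence, with $v_1$ and its derivatives evaluated at $(s,y_*,t)$,
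\[
\partial_tm=\partial_tv_1,\quad\partial_sm=\partial_sv_1,\quad m_{ss}\ge\partial_s^2v_1,\qquad
\partial_yv_1=0,\quad\partial_y^2v_1\le0 .
\]
We insert these relations into $f_1=\partial_tv_1+v_1\partial_sv_1+v_2\partial_yv_1-\Delta v_1$ and obtain
\[
\partial_tm+m\,\partial_sm-m_{ss}\le g\qquad\text{almost everywhere in }\{m>0\}.
\]

Let $\eta$ be smooth and convex, with $0\le\eta'\le1$ and $\eta=0$ on $(-\infty,k/2]$. Let $Q(\lambda)=\int_0^\lambda\tau\,\eta'(\tau)\,d\tau$. As measures,
\[
\partial_s^2\eta(m)=\eta''(m)(\partial_sm)^2+\eta'(m)\,\partial_s^2m\ge\eta'(m)\,m_{ss}.
\]
Therefore $\partial_t\eta(m)+\partial_sQ(m)-\partial_s^2\eta(m)\le g$ in the sense of distributions.

Now let $\eta$ converge uniformly to $(\cdot-k)_+$. It follows that the distribution $\mu_k$ defined by \eqref{kruzhkov} is nonnegative, and so it is a measure. Testing \eqref{kruzhkov} with cut-off functions which increase to $1$, we find that its mass equals $G+\int n_k(s,0)\,ds-\int n_k(s,T)\,ds$.
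\end{proof}

\subsubsection{The flux across the path}

We have no upper bound for $m$ along the path. For this reason we work with the bounded functions
\[
n=n_k-n_{2k},\qquad q=q_k-q_{2k},\qquad 0\le n\le k,\qquad 0\le q\le\tfrac32k^2 .
\]
Although $n$ is not a convex function of $m$, Lemma~\ref{entropy} controls its production:
\begin{equation}\label{layer}
\partial_tn+\partial_sq-\partial_s^2n=\mu_{2k}-\mu_k\le\mu_{2k}.
\end{equation}

Let $H=\|v(0)\|_{H^1}^2$. Integration in $y$ gives $\int m(s,0)^2ds\le H$. Since $(m-k)_+\le m^2/4k$, we obtain
\begin{equation}\label{initial}
\int n(s,0)\,ds+\mu_{2k}\big(\R\times(0,T)\big)\le G+\int n_k(s,0)\,ds\le G+\frac H{4k}.
\end{equation}

Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. We test \eqref{layer} with $\zeta(s-\xi(t))$. This is justified by approximation, since $n$ and $q$ are continuous with compact support and $\xi$ is Lipschitz. We drop the nonnegative term at time $T$ and use \eqref{initial}. The result is
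\begin{align}
\iint\xi'\,n\,\zeta'(s-\xi)\,ds\,dt
&\le G+\frac H{4k}+\iint\big(q\,\zeta'(s-\xi)+n\,\zeta''(s-\xi)\big)\,ds\,dt\notag\\
&\le G+\frac H{4k}+\frac32k^2T+CkT .\label{flux}
\end{align}

We claim that, for almost every $t$ and for $s\in[\xi(t),\xi(t)+1]$,
\begin{equation}\label{pointwise}
\xi'\,n\ge k\,(\xi'-\varepsilon-2k).
\end{equation}
Indeed, $\xi'n=k\xi'-\xi'(k-n)$ and $0\le k-n\le k$. If $k-n=0$, the claim is clear. If $k-n>0$, then $m<2k$, and \eqref{ride} gives $\xi'\le2k+\varepsilon$. Thus $\xi'(k-n)\le k(2k+\varepsilon)$, which proves \eqref{pointwise}.

We insert \eqref{pointwise} into \eqref{flux}, use $\zeta'\ge0$ and $\int\zeta'=1$, and divide by $k$. For $k\ge1$ this yields
\[
\xi(T)-\xi(0)\le\int_0^T\varepsilon\,dt+\frac{G+H}k+CkT .
\]
The choice $k=1+\sqrt{(G+H)/T}$ proves Proposition~\ref{path}. \qed

\section{Rate of descent of the falling body}

We now prove Theorem~\ref{main}. Let $(u,h,\vartheta)$ be a weak solution, let $X$ be given by \eqref{defX}, and set
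\[
V^+=\limsup_{t\to\infty}\frac{|h(t)|}t,\qquad V^-=\liminf_{t\to\infty}\frac{e\cdot h(t)}t,\qquad
\D(T)=\int_0^T\|\nabla u\|^2dt .
\]
By \eqref{energy} and continuity, we have for all $T>0$
\begin{equation}\label{diss}
\D(T)\le E_0+We\cdot(h(T)-h(0)).
\end{equation}
In particular, $V^-\ge0$.

\subsection{The upper bound}

We apply Theorem~\ref{cost} with $A=\max\{a,1/W\}$, so that $\Lambda$ is the number defined in Theorem~\ref{main}. Let $\kappa=\sqrt{\Lambda/4\pi}+C\Lambda^{1/4}$ and $U(T)=|X(T)-X(0)|/T$. Since $|X-h|\le a$, inequality \eqref{diss} gives
\[
\D(T)\le E_0+2aW+WT\,U(T).
\]
We divide \eqref{eqcost} by $T$ and find, as $T\to\infty$,
\[
U\le\kappa\sqrt{WU}+CW+O(T^{-1/2})\le\tfrac12U+\tfrac12\kappa^2W+CW+O(T^{-1/2}).
\]
Hence $V^+\le(\kappa^2+2C)W$, and \eqref{upper} follows because $\Lambda\ge1$. By \eqref{energy}, the kinetic energy is $O(t)$.

\subsection{The lower bound}

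Let $N\ge2$ and $R=2a\exp N$. By mollifying a piecewise affine function we obtain a smooth nonincreasing $\varphi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[N,\infty)$, such that
\[
|\varphi'|\le\frac1{N-1},\qquad|\varphi''|\le\frac CN,\qquad\int|\varphi''|^2\le\frac C{N^2}.
\]
Define
\[
\psi(x)=-(e^\perp\cdot x)\,\varphi\Big(\log\frac{|x|}{2a}\Big),\qquad\Phi=\nabla^\perp\psi .
\]
The field $\Phi$ is smooth and divergence-free. It equals $e$ on $B(0,2a)$, vanishes for $|x|\ge R$, and satisfies $|\nabla\Phi|\le C/(N|x|)$. Moreover $\Delta\psi=-(e^\perp\cdot x)|x|^{-2}(\varphi''+2\varphi')$, so that
\begin{equation}\label{alpha}
\alpha^2:=\|\nabla\Phi\|^2=\|\Delta\psi\|^2=\pi\int\big(|\varphi''|^2+4|\varphi'|^2\big)\le\frac{4\pi}N+\frac C{N^2}.
\end{equation}

Let $w(x,t)=\Phi(x-X(t))$ and $I(t)=\int\varrho u\cdot w\,dx$. We use $w$, multiplied by cut-off functions of time, in \eqref{weak}. We have $\varrho=1$ on the support of $\nabla w$, and $\int(u-X')\cdot\nabla w\,dx=0$ because $u$ is divergence-free. Hence $I$ has an absolutely continuous representative, and
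\begin{equation}\label{momentum}
I'=W+\int(u-X')\cdot\big((u-X')\cdot\nabla w\big)\,dx-\int\nabla u:\nabla w\,dx .
\end{equation}
Lemma~\ref{means} and the Sobolev--Poincar\'e inequality give
\[
\|u-X'\|_{L^6(B(X,R))}^2\le CR^{2/3}\big(1+\log(R/b)\big)\|\nabla u\|^2 .
\]
Also $\|\nabla\Phi\|_{L^{3/2}}\le CR^{1/3}/N$. The first integral in \eqref{momentum} is therefore at most $\beta\|\nabla u\|^2$ in absolute value, where
\begin{equation}\label{beta}
\beta=\frac{CR}N\big(1+\log(R/b)\big).
\end{equation}

We average \eqref{momentum} over $(0,T)$. The kinetic energy is $O(T)$, so $I(T)=O(\sqrt T)$, and we get
\[
W\le\alpha\sqrt{\D(T)/T}+\beta\,\D(T)/T+O(T^{-1/2}).
\]
By \eqref{diss}, $\liminf\D(T)/T\le WV^-$. Consequently,
\begin{equation}\label{key}
1\le\alpha\sqrt{V^-/W}+\beta V^- .
\end{equation}
One of the two terms on the right is at least $1/2$, so that
\[
V^-\ge\min\Big\{\frac W{4\alpha^2},\frac1{2\beta}\Big\}.
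\]
The choice $N=2$ gives \eqref{lower}.

\subsection{Light bodies}\label{sec:light}

In this subsection the constants may depend on $a$ and $b$. Let $W$ be small, and put $\lambda=\log(1/W)$ and $V_0=W\lambda/4\pi$. Then $|\Lambda-\lambda|\le C$, and \eqref{upper} gives
\begin{equation}\label{lightup}
V^-\le V^+\le V_0\big(1+C\lambda^{-1/4}\big).
\end{equation}

We apply \eqref{key} with $R=1/(W\lambda^2)$, that is, with $N=\lambda-2\log\lambda-\log(2a)$. By \eqref{beta} we have $\beta\le CR$, and so $\beta V^-\le C/\lambda$ by \eqref{lightup}. It follows from \eqref{key} and \eqref{alpha} that
\begin{equation}\label{lightdown}
V^-\ge\frac W{\alpha^2}\Big(1-\frac C\lambda\Big)^2\ge V_0\Big(1-\frac{C\log\lambda}\lambda\Big).
\end{equation}

Every limit point $Y$ of $h(t)/t$ satisfies $|Y|\le V^+$ and $e\cdot Y\ge V^-$. By \eqref{lightup} and \eqref{lightdown},
\[
|Y-V_0e|^2\le(V^+)^2-2V_0V^-+V_0^2\le CV_0^2\lambda^{-1/4}\le CW^2\lambda^{7/4}.
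\]
This is \eqref{lamb}, and the proof of Theorem~\ref{main} is complete. \qed

\end{document}
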